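\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\ff{\mathbb{F}}
\def\TT{\mathbb{T}}
\def\Hi{\mathscr{H}_{\iota}}
\def\HF{\widehat{HF}}
\def\AA{\mathcal{A}}
\def\xx{\mathbf{x}}
\def\yy{\mathbf{y}}
\def\sym{\operatorname{Sym}}

\begin{document}

\title{The fixed locus of a nilpotent slice and branched double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nilpotent slices of Seidel and Smith carry an involution, and Floer cohomology in its fixed locus has been expected to recover the Heegaard Floer homology of the branched double cover of a link. We show that it does not. For the torus links $T_{p,q}$ with $p$ large and odd, its rank grows at least quadratically in $q$, while that of Heegaard Floer homology grows at most linearly. We deduce that the Ozsv\'ath-Szab\'o spectral sequence starting at Khovanov homology does not respect the $\delta$-grading. This disproves conjectures of Baldwin and Greene, and shows that the spectral sequence differs from Szab\'o's geometric spectral sequence.
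\end{abstract}

\maketitle

\section{Introduction}

To a link $\kappa\subset S^3$ one can associate its Khovanov homology $Kh^{i,j}(\kappa)$, and also the Heegaard Floer homology $\HF(\Sigma(\kappa))$ of its branched double cover. There are two known ways of passing from the first kind of invariant to the second, one symplectic and one based on the cube of resolutions. This paper concerns both. All coefficients are in $\ff=\zz/2\zz$.

Seidel and Smith \cite{SS1} defined a symplectic model for Khovanov homology using nilpotent slices, and Manolescu \cite{M2} extended it to $\mathfrak{sl}(n)$. He also proposed to study Floer cohomology in the fixed locus of an involution $\iota$ on these slices. We write $\Hi(\kappa)$ for the resulting group when $n=2$; it is called $Kh_{symp,inv}(\kappa)$ in \cite{SS2}. The motivation was an isomorphism
\begin{equation}\label{expected}
\Hi(\kappa)\cong\HF(\Sigma(\kappa)\,\#\,S^1\times S^2),
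\end{equation}
which is stated in \cite[Section 10.2]{M2} on the basis of work of Seidel and Smith that was then unpublished. The published version \cite{SS2} gives only a spectral sequence from the left hand side to the right. The reason is that the fixed locus is the complement of a divisor $\nabla$ in a symmetric product, and disks that meet $\nabla$ are counted only on the right. Tweedy \cite{T1}, \cite{T2} showed that the pages are knot invariants, and that the spectral sequence collapses for two-bridge knots. As far as we know, no example where it fails to collapse has been found.

The second construction is the spectral sequence of Ozsv\'ath and Szab\'o \cite{OS2}, from reduced Khovanov homology to $\HF(\Sigma(\kappa))$, up to orientation. Set $\delta=i-j/2$. We call the spectral sequence \emph{$\delta$-graded} if $d_2$ raises $\delta$ by one, so that $E_3$ inherits the grading, $d_3$ raises $\delta$ by one, and so on. Baldwin \cite{Ba} and Greene \cite{Gr} conjectured that this always holds. Szab\'o \cite{Sz} then constructed a combinatorial spectral sequence, which is $\delta$-graded by definition and is conjectured to be the same as that of \cite{OS2}. Computer calculations in \cite{Sd} and \cite{LOT2} support these conjectures.

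Our main result is that (\ref{expected}) is false.

\begin{theorem}\label{growth}
Let $p$ be a sufficiently large odd integer. There are constants $c,C>0$, depending on $p$, such that the torus links $T_{p,q}$, $q\geq1$, satisfy
$$\dim\Hi(T_{p,q})\geq cq^2,\qquad \dim\HF(\Sigma(T_{p,q}))\leq Cq.$$
\end{theorem}

In fact, no invariant of three-manifolds can be put on the right hand side of (\ref{expected}).

\begin{corollary}\label{cover}
There are two knots with diffeomorphic branched double covers whose groups $\Hi$ have different dimensions.
\end{corollary}

The same examples settle the conjectures about the cube of resolutions.

\begin{theorem}\label{delta}
For $p$ as in Theorem~\ref{growth} and $q$ large, the Ozsv\'ath-Szab\'o spectral sequence of $T_{p,q}$ is not $\delta$-graded. In particular, there is no isomorphism between it and Szab\'o's spectral sequence which respects the $\delta$-grading on Khovanov homology.
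\end{theorem}

The source of the discrepancy is local. Consider three radial arcs in an annulus, at angles $0$, $2\pi/3$ and $4\pi/3$. In the third symmetric product their wrapped Floer complex is acyclic. However, the rectangles which make it acyclic all meet $\nabla$, and when $\nabla$ is removed a large homology group appears. The annulus occurs as the twisting region in a diagram of $T_{p,q}$, and the work lies in showing that enough of this local homology survives in the closed link. We do this by assembling the groups for all $q$ into a ring, and finding three algebraically independent elements in it.

The proof does not give an explicit value of $p$. Also, Theorem~\ref{delta} compares two spectral sequences; we do not prove that the last page of Szab\'o's has a different total rank from $\HF$.

This paper is organized as follows. In Section~\ref{sec:fixed} we review Floer theory in the fixed locus. In Section~\ref{sec:torus} we study a diagram for torus links, and approximate its Floer complex by an algebra of strands. Section~\ref{sec:alg} contains the calculations in that algebra. We prove Theorem~\ref{growth} in Section~\ref{sec:growth}, and the other two results in Section~\ref{sec:cube}. The last section lists some questions.

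Several ingredients come from earlier work. Our algebra is a variant of the strands algebra of Lipshitz, Ozsv\'ath and Thurston \cite{LOT1}, and we identify it with a Floer complex by the method of Auroux \cite{A}. Its central elements are known in the affine nil-Hecke ring (see \cite{La}), and their role is modeled on the eigenmaps of the full twist in \cite{EH}. The analysis of corners at a branch point is the one used for the contact class in \cite{HKM}. The choice of examples was suggested by the conjectures in \cite{GOR}, although we do not use them.

\section{Floer cohomology in the fixed locus}\label{sec:fixed}

\subsection{The anti-diagonal}
Let $f$ be a polynomial with $2m$ distinct roots, and let
$$S=\{(\zeta,\eta)\in\cc^2\mid\eta^2=f(\zeta)\}.$$
This is a surface of genus $m-1$ with two punctures. It has the involution $\iota(\zeta,\eta)=(\zeta,-\eta)$, whose fixed points we call \emph{branch points}. In $X_r=\sym^r(S)$ we have the diagonal $\Delta$ and the \emph{anti-diagonal}
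$$\nabla=\{P+\iota P+Q\mid P\in S,\ Q\in X_{r-2}\}.$$
An $r$-tuple of circles in $S$ is \emph{separated} if their projections to the $\zeta$-plane are disjoint. Their product is then a torus in $X_r-(\Delta\cup\nabla)$.

An arc between two roots of $f$ lifts to a circle in $S$. A \emph{bridge diagram} is a pair of crossingless matchings of the roots. It determines a link $\kappa$ and two tori $\TT_\alpha,\TT_\beta\subset X_m$. We use the following facts from \cite[Section 7]{M1} and \cite{SS2}; for invariance see also \cite{T1} and \cite{HLS}.
\begin{itemize}
\item The fixed locus in the nilpotent slice is $X_m-\nabla$. The group $\Hi(\kappa)$ is the Floer cohomology of $\TT_\alpha$ and $\TT_\beta$ in $X_m-\nabla$, and up to isomorphism it depends only on $\kappa$.
\item The Floer cohomology of the same tori in $X_m$ is $\HF(\Sigma(\kappa)\# S^1\times S^2)$, up to orientation. Its dimension is $2\dim\HF(\Sigma(\kappa))$.
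\end{itemize}
Mirroring a link dualizes the complexes, so orientation conventions do not affect our statements.

We use the usual perturbations of the complex structure on $X_r$, as in \cite{OS1}, keeping it unchanged near $\Delta$ and $\nabla$. A holomorphic polygon then has a nonnegative domain and nonnegative intersection numbers with $\Delta$ and $\nabla$. These numbers vanish only if the intersections are empty. All domains have multiplicity zero at the punctures. If the circles are lifts of arcs, then $\iota$ reverses each of them, so every periodic domain satisfies $\iota_*D=-D$. Such diagrams are therefore admissible.

\subsection{Index formulas}
Let $\phi$ be a class of polygons with inputs $\xx_i\in\TT_{i-1}\cap\TT_i$, $1\leq i\leq k$, and output $\yy\in\TT_0\cap\TT_k$. Its boundary runs counterclockwise from $\yy$ along $\TT_0$ to $\xx_1$, then along $\TT_1$, and so on. Denote by $\mu(\phi)$ its Maslov index, by $e(\phi)$ the Euler measure of its domain, and by $\Delta(\phi),\nabla(\phi)$ its intersection numbers with the two divisors. By \cite{R}, \cite{Li} and \cite{Sa},
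\begin{equation}\label{ind1}
\mu=\Delta+2e-(k-1)r/2,
\end{equation}
and for strips ($k=1$) we also have
\begin{equation}\label{ind2}
\mu=e+n_{\xx}+n_{\yy}.
\end{equation}
Here $n_\xx$ is the sum, over the points of $\xx$, of the average multiplicity of the domain in the four adjacent quadrants.

The discriminant $\prod_{i<j}(\zeta_i-\zeta_j)^2$ is a function on $X_r$ with divisor $\Delta+2\nabla$. Hence
\begin{equation}\label{wind}
\Delta(\phi)+2\nabla(\phi)=\text{winding number of the discriminant along }\partial\phi.
\end{equation}

\subsection{Gradings}\label{sec:grad}
The holomorphic form
$$\Omega=\prod_{i<j}(\zeta_i-\zeta_j)\cdot\frac{d\zeta_1}{\eta_1}\wedge\dots\wedge\frac{d\zeta_r}{\eta_r}$$
on $X_r$ has a simple zero along $\nabla$ and no other zeros. A separated torus is \emph{graded} if we have chosen a real lift of the phase of $\Omega$ on it. This is possible for lifts of arcs, since the phase is then pulled back from a cube. Intersection points of graded tori have integer degrees $\delta$, with
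\begin{equation}\label{deltaeq}
\delta(\yy)-\sum\delta(\xx_i)=\mu(\phi)+2\nabla(\phi).
\end{equation}

We can count each polygon with weight $\hbar^{\nabla(\phi)}$, where $\hbar$ is a variable of degree $-2$. This gives graded complexes and operations over $\ff[\hbar]$. Setting $\hbar=0$ gives Floer theory in $X_r-\nabla$, and setting $\hbar=1$ gives Floer theory in $X_r$. In particular, $\dim\Hi(\kappa)\geq2\dim\HF(\Sigma(\kappa))$. Until Section~\ref{sec:cube} we take $\hbar=0$.

\section{A diagram for torus links}\label{sec:torus}

\subsection{Generators}
Fix an odd integer $p\geq3$. On an annulus in the plane we use the coordinates
$$\zeta=\exp(-h+2\pi i\theta/p),\qquad h\in[0,1],\quad\theta\in\rr/p\zz.$$
The roots of $f$ will be the $2p$ points with $\theta\in\zz$ and $h\in\{0,1\}$. We call $h$ the \emph{height}, and denote by $o_j$ the branch point with $\theta=j$, $h=0$. Since $p$ is odd, the preimage of the open annulus in $S$ is connected. We identify it with $(\rr/2p\zz)\times(0,1)$.

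For integers $q\geq0$ and $j$, consider the arc $\theta=j+qh$. The arcs with $1\leq j\leq r$ give a torus $\TT^q\subset X_r$. Let $C_r(q)$, $q\geq1$, be the Floer complex of $\TT^0$ and $\TT^q$ in $X_r-\nabla$. We need two cases:
\begin{itemize}
\item $r=p$ and $q$ is arbitrary. The arcs form a bridge diagram of $T_{p,q}$, so $C_p(q)$ computes $\Hi(T_{p,q})$.
\item $r=3$ and $q$ is a multiple of $2p$.
\end{itemize}

Let $\Lambda\subset\zz$ consist of the integers congruent to one of $1,\dots,r$ modulo $p$. The lines $\theta=a$ and $\theta=b+qh$ meet at height $(a-b)/q$. Thus a generator $\xx$ determines a bijection $w:\Lambda\to\Lambda$, $b\mapsto a$, which commutes with translation by $p$ and has \emph{displacements} $w(b)-b$ in $[0,q]$. The displacements $0$ and $q$ correspond to branch points. Any other point of $\xx$ also records a lift to $S$, that is, a choice of $b$ modulo $2p$. The same description applies to the generators for $\TT^{q'}$ and $\TT^{q'+q}$.

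We picture $w$ as a collection of strands from $b$ to $w(b)$. A \emph{crossing} is a pair $b<b'$ with $w(b)>w(b')$, taken up to simultaneous translation by $p$. Let $\ell$ be the number of crossings, and set
$$W=\frac1p\sum_{b=1}^r\bigl(w(b)-b\bigr)\in\zz.$$
For a class $\phi$, let $\nu(\phi)$ be the sum of its multiplicities at the two points over $\zeta=0$.

\begin{lemma}\label{winding}
For a class of polygons on tori $\TT^{q_0},\dots,\TT^{q_k}$ with $q_0<\dots<q_k$,
$$\nu=W(\yy)-\sum W(\xx_i),\qquad \Delta+2\nabla=\sum\ell(\xx_i)-\ell(\yy)+(r-1)\nu.$$
\end{lemma}

\begin{proof}
The number $\nu$ is the winding number of $\zeta_1\cdots\zeta_r$ along the boundary. On $\TT^q$ each $\theta$ changes by $q$ times the change in $h$, and this gives the first formula.

For the second we use (\ref{wind}). After dividing the discriminant by $(\zeta_1\cdots\zeta_r)^{r-1}$, each pair of points contributes a factor $g(\xi)=4\sinh^2(\xi/2)$, where $\xi=\log(\zeta_i/\zeta_j)$. On the imaginary axis $g$ is negative, apart from double zeros at $2\pi i\zz$. On each torus $\xi$ ranges over a segment which crosses that axis, so $\arg g$ has a preferred branch, equal to $\pi$ on the axis. At a generator, the two segments and the axis bound a triangle. The zeros of $g$ on its third side correspond to the crossings between the two strands. Hence the two branches differ by $2\pi$ times the number of these crossings. Summing over pairs and corners gives the formula. The sign can be read off from an empty rectangle, for which $\Delta=1$ and the input has one more crossing than the output.
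\end{proof}

We also record what happens at $o_j$, $1\leq j\leq r$. Two of the four quadrants there lie in regions that contain a puncture. If $a_j,a_j'$ are the multiplicities of a class of strips in the other two, then
\begin{equation}\label{corner}
a_j+a_j'=[o_j\in\xx]-[o_j\in\yy],
\end{equation}
where a bracket is $1$ if the statement holds and $0$ otherwise. Suppose that the domain is nonnegative, or that all $a_j$ vanish. Then $|a_j|,|a_j'|\leq1$. Each circle contains only two corners, so the boundary of the domain has multiplicity at most $3$ in absolute value everywhere.

\subsection{An algebra of strands}
To \emph{resolve} a crossing $b<b'$ is to exchange the endpoints of its two strands, and likewise for all translates. By the usual description of Bruhat covers in the affine symmetric group, this lowers $\ell$ by exactly one if and only if
\begin{equation}\label{bruhat}
\begin{gathered}
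\min\bigl(b'-b,\ w(b)-w(b')\bigr)<p,\text{ and}\\
\text{no strand starts in }(b,b')\text{ and ends in }(w(b'),w(b)).
\end{gathered}
\end{equation}

A \emph{sheet choice} is a subset $\sigma\subset\Lambda$ containing exactly one of $b,b+p$ for each $b\in\Lambda$. Let $\AA_r$ have as a basis the pairs $(w,\sigma)$, where $w$ is a bijection of $\Lambda$ commuting with translation by $p$. Set
$$(w,\sigma)(w',\sigma')=\begin{cases}(ww',\sigma')&\text{if }\sigma=w'(\sigma')\text{ and }\ell(ww')=\ell(w)+\ell(w'),\\0&\text{otherwise.}\end{cases}$$
The condition on $\ell$ says that no two strands cross twice. Define $d(w,\sigma)$ to be the sum of the resolutions $(w'',\sigma)$ of those crossings which satisfy (\ref{bruhat}) and lie \emph{on one sheet}, meaning that $b,b'$ are both in $\sigma$ or both outside it. Note that $d$ preserves both $\sigma$ and $w(\sigma)$.

We send a generator of $C_r(q)$ to the sum of all $(w,\sigma)$ compatible with its lifts. Thus each point that is a branch point contributes a sum of two choices. This identifies $C_r(q)$, as a vector space, with a subspace $\AA_r(q)\subset\AA_r$.

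\begin{proposition}\label{strands}
The terms with $\nu=0$ in the Floer differential and in the triangle product on $X_r-\nabla$ are the differential and the product of $\AA_r$.
\end{proposition}

\begin{proof}
Call a region \emph{blocked} if it contains a puncture or a point over $\zeta=0$. The other regions lie over the annulus, and we give them the flat structure $(\theta,h)$. At a branch point they form two wedges, one on each sheet, which we place opposite each other in a flat chart. All the curves are then straight. For a nonnegative class with $\nu=0$, the Gauss-Bonnet formula gives $e=0$ for strips and $e=r/4$ for triangles. By (\ref{ind1}) and Lemma~\ref{winding},
\begin{equation}\label{flat}
\mu=\Delta,\qquad \mu+2\nabla=\sum\ell(\xx_i)-\ell(\yy).
\end{equation}

For strips, the unblocked regions are parallelograms. By \cite{SW}, the classes of index one which contribute are the empty rectangles, each counted once. The input occupies the lowest and the highest corner. Thus the output is the resolution of a crossing on one sheet, and $\nabla=0$ says that $\ell$ drops by one. Conversely, such a resolution determines an immersed parallelogram in $S$. Its class has a holomorphic representative for the unperturbed complex structure, so $\Delta,\nabla\geq0$. Since $\Delta+2\nabla=1$, we get $\mu=\Delta=1$ and $\nabla=0$. A branch point can only be an input corner, and it is available on both sheets. This agrees with our embedding into $\AA_r$.

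For triangles, first translate the middle curves slightly to remove triple points. There are no holomorphic triangles of negative index, by (\ref{flat}). There are no nonconstant strips of index at most zero, by (\ref{ind2}) and admissibility. Hence we may count triangles using the unperturbed complex structure. A triangle of index zero misses $\Delta$, so it is an $r$-tuple of triangles in $S$. Each of them is a lift of the Euclidean triangle bounded by three of our lines, and is regular. Conversely, two strands that can be concatenated determine such a Euclidean triangle, possibly a small one. Its sides come in the correct cyclic order, and it lifts when the sheets match. An $r$-tuple of these has $\Delta,\nabla\geq0$. By (\ref{flat}) it has $\mu=\nabla=0$ exactly when the numbers of crossings add.
\end{proof}

\subsection{The spectral sequence}
By Lemma~\ref{winding}, the differential on $C_r(q)$ does not decrease $W$. We get a convergent spectral sequence $E_s^{(r)}(q)$, in which $d_s$ raises $W$ by $s$ and $E_1^{(r)}(q)=H(\AA_r(q))$.

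\begin{proposition}\label{mult}
The sums $E_s^{(r)}=\bigoplus_qE_s^{(r)}(q)$ form a spectral sequence of algebras, with the product on $E_1^{(r)}$ induced from $\AA_r$.
\end{proposition}

\begin{proof}
The shear $(\theta,h)\mapsto(\theta+q'h,h)$ extends to the plane, by a rotation of the inner disk. It lifts to a diffeomorphism of $S$ which commutes with $\iota$ and takes $(\TT^0,\TT^q)$ to $(\TT^{q'},\TT^{q'+q})$. It changes the complex structure within the class of $\iota$-invariant ones. The continuation map for such a change is filtered. It is the identity on the associated graded, because a nonnegative class of strips with $\mu=\nu=0$ is constant. The same holds for the small translations used above. With these identifications, counting triangles gives filtered chain maps $C_r(q')\otimes C_r(q)\to C_r(q'+q)$. They induce products on all pages, satisfying the Leibniz rule. These products come from the one on $E_1^{(r)}$, which is given by Proposition~\ref{strands} and is associative.
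\end{proof}

\section{Calculations with strands}\label{sec:alg}

\subsection{Central elements}
For $\lambda\in(2p\zz)^r$, let $t_\lambda$ be the bijection with displacement $\lambda_j$ on the residue class $j$. It preserves every sheet choice, and
\begin{equation}\label{length}
\ell(t_\lambda)=\frac1p\sum_{i<j}|\lambda_i-\lambda_j|.
\end{equation}
Let $[\lambda]$ be the sum of the elements $(t_{\lambda'},\sigma)$, over all $\sigma$ and all distinct rearrangements $\lambda'$ of $\lambda$. For $0\leq n\leq r$, set
$$z_n=[(2p,\dots,2p,0,\dots,0)]\in\AA_r(2p),$$
with $n$ nonzero entries. We write $t_I$ for the term which moves a set $I$ of $n$ residues.

\begin{lemma}\label{central}
(i) Each $z_n$ is a central cycle in $\AA_r$.

(ii) If $\lambda,\lambda'$ are both nonincreasing, then $[\lambda][\lambda']=[\lambda+\lambda']$.

(iii) Suppose that the $n$ largest displacements of $w$ exceed the others by more than $p$. Then $z_n(w,\sigma)=(t_Iw,\sigma)$, where $I$ consists of the endpoints of those $n$ strands.
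\end{lemma}

\begin{proof}
We have $t_Iw=wt_{w^{-1}(I)}$, and $\ell(t_I)$ depends only on $n$. This proves centrality.

A crossing of $t_I$ is a pair $b<b'<b+2p$ with the residue of $b$ in $I$ and that of $b'$ outside $I$. The two differences in (\ref{bruhat}) add up to $2p$ and neither equals $p$. No strand lies in between, so (\ref{bruhat}) holds. The resolution has the strands $b\mapsto b'$ and $b'\mapsto b+2p$. We obtain the same result if we exchange the two residues in $I$ and resolve the crossing $b'<b+2p$. The two crossings lie on one sheet for the same $\sigma$. Hence the terms of $dz_n$ cancel in pairs.

By (\ref{length}), the product of two translations is nonzero exactly when their vectors are nonincreasing for a common ordering of the residues. This gives (ii).

In (iii), call the $n$ strands fast and the others slow. No slow strand overtakes a fast one in $w$, so no pair crosses twice in $t_Iw$. Any other set $J$ of $n$ residues contains the endpoint of a slow strand and omits that of a fast one. The fast strand has overtaken the translate of the slow one that ends just to its left, and $t_J$ makes this pair cross again.
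\end{proof}

\subsection{Three strands}
Now let $r=3$, and set $B=\bigoplus_{k\geq1}\AA_3(2pk)$. We identify $\Lambda$ with $\zz$, preserving the order, so that translation by $p$ becomes translation by $3$. This shows that the differential graded algebra $B$ is independent of $p$. In the new coordinates its $k$th summand $B_k$ has displacements in $[0,6k]$.

\begin{lemma}\label{finite}
$H(B)$ is a finitely generated module over $\ff[z_0,z_1,z_2,z_3]$.
\end{lemma}

\begin{proof}
Take a generator of $B_k$ with $k>8$, and displacements $d_1\geq d_2\geq d_3$. Set $d_0=6k$ and $d_4=0$. For some $n$ we have $d_n-d_{n+1}>12$. Lowering $d_1,\dots,d_n$ by $6$ gives a generator of $B_{k-1}$, with the same strands at branch points. By Lemma~\ref{central}(iii), its product with $z_n$ is the original generator. Thus $B$ is finitely generated over a Noetherian ring, and so is its homology.
\end{proof}

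The next lemma is the place where removing $\nabla$ matters.

\begin{lemma}\label{indep}
The classes $z_0,z_1,z_2$ are algebraically independent in $H(B)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the set of even integers. Call $(w,\sigma)$ \emph{spread} if $w(\sigma)=\sigma$ and the strands starting at $0,1,2$ have displacements $d_1\gg d_2\gg d_3\gg0$. We refer to these strands, and to their translates, as the first, second and third. The translates starting at $0,4,2$ end at even integers $2m_1,2m_2,2m_3$. The vector $m=(m_1,m_2,m_3)$ has entries distinct modulo $3$, and it determines $w$.

Let us compute the differential of a spread element. By (\ref{bruhat}), the two strands of a crossing that contributes start, or end, at distance $1$ or $2$. Distance $1$ is excluded by the sheet condition. If they start at distance $2$, they are the first and third strands, because the one on the left must be the faster. The second strand then lies between them, so there is no contribution. If they end at distance $2$, the remaining strand lies between them exactly when it is the second. Therefore
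\begin{equation}\label{dm}
dm=(m_1-1,m_2+1,m_3)+(m_1,m_2-1,m_3+1)
\end{equation}
if $m_1-m_2\equiv m_2-m_3\equiv1\pmod3$. In the only other case both differences are congruent to $2$, and $dm=0$.

The two terms in (\ref{dm}) differ by $(1,-2,1)$. Hence the linear map $\psi$ which takes $m$ to its class in the group ring of $\zz^3/\zz(1,-2,1)$ vanishes on differentials of spread elements.

Suppose that $Q(z_0,z_1,z_2)=dy$ for a homogeneous polynomial $Q$. Choose a spread cycle $m$ whose gaps are much larger than all displacements in $y$ and $Q$. Then $Qm=d(ym)$. We can discard the terms of $ym$ with $w(\sigma)\neq\sigma$, since $d$ preserves $w(\sigma)$. The remaining terms are spread, so $\psi(Qm)=0$. On the other hand, Lemma~\ref{central}(iii) gives
$$z_0^{e_0}z_1^{e_1}z_2^{e_2}\cdot m=m+3(e_1+e_2,\,e_2,\,0).$$
For different $(e_1,e_2)$ these vectors are distinct modulo $(1,-2,1)$. Thus $Q=0$.
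\end{proof}

\section{Growth of the Floer groups}\label{sec:growth}

We have to show that powers of $z_0,z_1,z_2$ are permanent cycles in $E^{(p)}_s$, and that they remain independent on the last page. Both arguments use the following calculation. For a class of strips from $\xx$ to $\yy$, let $F(h)$ be the mean multiplicity of its domain on the circle of height $h$ in $S$. This circle has length $2p$. The integral of the multiplicity over it is the total change of $\theta$ along the part of the boundary at heights less than $h$. Hence
\begin{equation}\label{mean}
2F(h)=\frac qp\sum_{P\in\yy}\min(h(P),h)-\frac qp\sum_{P\in\xx}\min(h(P),h).
\end{equation}
The circle meets the curves $4r$ times. If the boundary multiplicities are at most $3$, the multiplicity at any point of the circle is therefore within $12r$ of $F(h)$.

\subsection{Permanent cycles}
In this subsection $r=p$.

\begin{lemma}\label{bound}
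There is a constant $A$, depending only on $p$, with the following property. Let $q$ be a multiple of $2p$, and let $\xx$ be a generator of $C_p(q)$ made of branch points. For any class $\phi$ from $\xx$ to a generator $\yy$, the number $\mu(\phi)-2\nabla(\phi)$ depends only on $\xx$ and $\yy$, and differs from $W(\yy)-W(\xx)$ by at most $A$.
\end{lemma}

\begin{proof}
The shear by $q$ lifts to a power of a separating Dehn twist. Hence the $j$th circles of $\TT^0$ and $\TT^q$ cobound a periodic domain $D_j$. By (\ref{corner}), a periodic domain is determined by the numbers $a_j$, so the $D_j$ span all periodic domains. We have $\iota_*D_j=-D_j$, and $\iota$ fixes $\xx$. Thus $e$, $n_\xx$ and $\nu$ vanish on $D_j$. By (\ref{ind1}), (\ref{ind2}) and Lemma~\ref{winding}, so do $\mu$ and $\nabla$. This proves the first claim.

After adding multiples of the $D_j$, we may assume that all $a_j$ vanish. The boundary multiplicities of $\phi$ are then at most $3$. We write $O(1)$ for a quantity bounded in terms of $p$. Sum (\ref{mean}) over the heights of the points of $\xx$ and $\yy$. The mixed terms cancel, and we get
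$$2(n_\xx+n_\yy)=G(\yy)-G(\xx)+O(1),\qquad G(\xx)=\frac qp\sum_{P,P'\in\xx}\min\bigl(h(P),h(P')\bigr).$$
Two strands with displacements $d,d'$ cross $|d-d'|/p+O(1)$ times. Since $2\min(h,h')=h+h'-|h-h'|$, it follows that $G=pW-\ell+O(1)$. Equations (\ref{ind1}) and (\ref{ind2}) now give
$$\mu+\Delta=2(n_\xx+n_\yy)=\ell(\xx)-\ell(\yy)+p\nu+O(1).$$
Subtracting the second formula of Lemma~\ref{winding}, we obtain $\mu-2\nabla=\nu+O(1)$.
\end{proof}

\begin{proposition}\label{perm}
There is an integer $N$ such that each $z_n^N$ is a permanent cycle in $E^{(p)}_s$.
\end{proposition}

\begin{proof}
If a central element $z$ survives to $E_s$, then $d_s(z^2)=2z\,d_sz=0$. By induction, $z_n^{2^a}$ survives to $E_{a+1}$. Take $a\geq A+1$ and $N=2^a$.

By Lemma~\ref{central}(ii), $z_n^N$ is a sum of generators made of branch points, all with $W=2Nn$. The complex splits into summands, with two generators in the same summand when they are joined by a class of strips. By Lemma~\ref{bound}, each summand which contains a term of $z_n^N$ has a relative grading by $\mu-2\nabla$, and the differential raises it by one. The spectral sequence respects these splittings and gradings. Every generator whose degree is one more than that of a term of $z_n^N$ has $W\leq2Nn+A+1$. Hence $d_s(z_n^N)=0$ for $s>A+1$.
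\end{proof}

\subsection{Reduction to three strands}
Call a generator of $C_p(2pk)$ \emph{frozen} if it contains $o_4,\dots,o_p$. Deleting these points gives a generator of $C_3(2pk)$.

\begin{lemma}\label{freeze}
For suitable almost complex structures, projection onto the frozen generators is a filtered chain map $C_p(2pk)\to C_3(2pk)$. On $E_1$ it takes each monomial in $z_0,z_1,z_2$ to the monomial of the same name.
\end{lemma}

\begin{proof}
Consider a nonnegative class whose output is frozen. By (\ref{corner}), its input is frozen and its domain vanishes near $o_4,\dots,o_p$. The domain therefore has no boundary on the circles through these points. Such domains are exactly the nonnegative domains of the diagram with $r=3$.

Choose a small disk around each of $o_4,\dots,o_p$. Take the almost complex structure to be a product on the set of configurations with one point in each disk and three points away from them. A holomorphic strip with the given domain stays in this set. It consists of $p-3$ constant strips and a strip in $X_3$, with the same values of $\mu$, $\nabla$ and $\nu$. This proves the first claim. For the second, Lemma~\ref{central}(ii) shows that $z_0^{e_0}z_1^{e_1}z_2^{e_2}=[2p(e_1+e_2,e_2,0,\dots,0)]$, for both values of $r$.
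\end{proof}

\begin{lemma}\label{collapse}
For $p$ sufficiently large, the spectral sequence $E_s^{(3)}$ collapses at $E_1^{(3)}=H(B)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{finite}, the algebra $H(B)$ is generated in degrees $k\leq k_0$, for some $k_0$ independent of $p$. By Proposition~\ref{mult}, it suffices to show that the differential of $C_3(2pk)$ has no terms with $\nu>0$ when $k\leq k_0$.

Let $\phi$ be a nonnegative class with $\nu>0$. By (\ref{mean}) we have $F\leq3k_0$. Hence $n_\xx+n_\yy$ is bounded by a constant independent of $p$. The region containing the points over $\zeta=0$ is connected, since it has branch points in its interior. The same is true of the region containing the punctures, after we fill them in. These two regions have equal Euler measures, the other regions are parallelograms, and the closed surface has Euler characteristic $4-2p$. Thus each of the two has Euler measure $2-p$, and $e(\phi)\leq2-p$. For $p$ large, (\ref{ind2}) gives $\mu(\phi)<1$.
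\end{proof}

\subsection{Proof of Theorem~\ref{growth}}
The complex $C_p(1)$ has two generators, and its homology has dimension at least two by Section~\ref{sec:grad}. Its differential is therefore zero. Let $u$ be the generator $\{o_1,\dots,o_p\}$. It is a permanent cycle, and $u^{2p}=z_0$.

Write $q=j+2pNk$ with $1\leq j\leq2pN$. By Proposition~\ref{perm} we have classes
$$u^j\,z_0^{Ne_0}z_1^{Ne_1}z_2^{Ne_2}\in E_\infty^{(p)}(q),\qquad e_0+e_1+e_2=k.$$
Multiply them by $u^{2pN-j}$, and apply the map of spectral sequences given by Lemma~\ref{freeze}. We get distinct monomials in $z_0,z_1,z_2$, lying in $E^{(3)}_\infty$. By Lemmas~\ref{collapse} and~\ref{indep} they are linearly independent. Hence
$$\dim\Hi(T_{p,q})\geq\binom{k+2}{2},$$
which gives the lower bound.

For the upper bound, write $q=j+2pk$ with $0\leq j<2p$. The shear by $2p$ lifts to a Dehn twist about the curve $h=1/2$. Thus $\Sigma(T_{p,q})$ is obtained from $\Sigma(T_{p,j})$ by $\pm1/k$ surgery on a knot which depends only on $j$. By the surgery exact triangle (see \cite{OS2}), increasing $k$ by one changes $\dim\HF$ by at most the dimension for the $0$-surgery. \qed

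\section{The cube of resolutions}\label{sec:cube}

In this section we carry out the construction of \cite{OS2} over $\ff[\hbar]$.

\subsection{The multi-diagram}
Let $D$ be a connected diagram of $\kappa$ with $k\geq1$ crossings. Around each crossing $c$ draw a small square with its vertices on the four strands, and a slightly larger disk $U_c$. Take the $4k$ vertices as the roots of $f$. The $\alpha$-arcs are the parts of $D$ outside the squares.

Each resolution of $c$ is represented by a pair of opposite sides of the square. The crossing itself is represented by a diagonal, together with an arc in $U_c$ joining the other two vertices. Thus every $v\in\{0,1,\infty\}^k$ gives a bridge diagram of the corresponding partial resolution. From the three pairs of arcs in $U_c$ we select one arc each, so that the selected arcs form a triangle.

The preimage of $U_c$ is a torus with two holes, and each pair of arcs lifts to two parallel circles. We keep the lift of the selected arc. We slide the other circle over it, so that it becomes a boundary component $\partial_c$, the same for all $v$. Call the resulting tuple $\beta^v$. It is separated. It can also be graded: as a point goes around $\partial_c$, the factors $d\zeta$, $\eta^{-1}$ and $\prod(\zeta_i-\zeta_j)$ of $\Omega$ wind $1$, $-2$ and $1$ times.

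Join the two punctures of $S$ by a tube containing the basepoint. After the standard small perturbations, $(\alpha,\{\beta^v\})$ becomes a Heegaard multi-diagram of the kind used in \cite{OS2}, for the union of $\kappa$ with a split unknot $O$. It is admissible. Indeed, outside the disks $U_c$ a periodic domain is anti-invariant under $\iota$, so it has both signs unless it vanishes there. In the latter case it is a periodic domain of the standard local model. The spectral sequence does not depend on the choice of multi-diagram \cite{Ba}.

\subsection{A deformation of the Khovanov complex}
Let $CKh(D)$ be the unreduced Khovanov complex, with its gradings $i$ and $\delta$.

\begin{proposition}\label{cube}
There is an $\ff[\hbar]$-linear differential on $CKh(D)\otimes\ff[\hbar]$, which raises $\delta$ by one and strictly raises $i$, such that:
\begin{itemize}
\item[(i)] the part raising $i$ by one is the Khovanov differential;
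\item[(ii)] at $\hbar=1$, the filtration by $i$ gives the Ozsv\'ath-Szab\'o spectral sequence of $\kappa\amalg O$;
\item[(iii)] at $\hbar=0$, the homology is $\Hi(\kappa)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The mapping cone.} By (\ref{deltaeq}), each structure constant over $\ff[\hbar]$ is the Heegaard Floer constant multiplied by a power of $\hbar$, which is determined by the degrees. Recall the proofs of handleslide invariance \cite[Section 9]{OS1} and of the link surgeries spectral sequence \cite[Section 4]{OS2}. They use the associativity relations, the fact that nearest point maps are isomorphisms, and counts of polygons whose inputs are the canonical generators $\Theta$.

The counts which vanish also vanish over $\ff[\hbar]$. Each of the other counts is realized in a class that has one component for each curve, as are the leading terms of the nearest point maps. A component lies near its curve, or near the preimage of the triangle in $U_c$. Different components have disjoint projections to the plane, so these classes have $\nabla=0$. In particular the degrees of the generators $\Theta$ are compatible around each face of the cube. We can therefore grade the tori so that $\Theta$ has degree one on every edge.

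It follows that both proofs apply over $\ff[\hbar]$. The handleslides induce homogeneous homotopy equivalences. We also obtain a graded iterated mapping cone
$$\bigoplus_{v\in\{0,1\}^k}CF(\alpha,\beta^v),$$
which is quasi-isomorphic to the Floer complex of the bridge diagram of $\kappa$. This complex satisfies (ii) and (iii).

\emph{The vertices.} For $v\in\{0,1\}^k$, consider the bridge diagram before the handleslides. Its arcs meet only at their endpoints, and they form the $c_v$ circles of the resolution. A generator consists of every other branch point on each circle, so there are $2^{c_v}$ generators. This is also the rank at $\hbar=1$. Hence the differential vanishes, and all generators lie in the torsion $\mathrm{Spin}^c$ structure.

Let $\xx,\yy$ differ on a single circle, which has $2a$ branch points on it and $2b$ inside it. Order them so that the domain of a class $\phi$ joining them projects to the disk bounded by the circle. The preimage of that disk has Euler measure $2-a-2b$, and $n_\xx+n_\yy=a+2b$. Since $\iota$ fixes $\xx$ and $\yy$, the values for $\phi$ are half of these. By (\ref{ind2}), $\mu(\phi)=1$. The discriminant winds $a-1+2b$ times along $\partial\phi$, so (\ref{ind1}) and (\ref{wind}) give
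$$\mu(\phi)+2\nabla(\phi)=(a-1+2b)+(2-a-2b)=1.$$
Thus $\nabla(\phi)=0$. It follows that $\delta$ agrees with the Maslov grading, up to a constant depending on $v$. Under the identification of the vertex groups with $CKh(D)$ in \cite{OS2}, the same is true of the $\delta$-grading on the Khovanov complex.

Replace each vertex by its homology, which is free over $\ff[\hbar]$, using homological perturbation. This gives a differential on $CKh(D)\otimes\ff[\hbar]$ which strictly raises $i$.

\emph{The edges.} At $\hbar=1$ the map along an edge from $v$ to $v'$ is Khovanov's map, by \cite{OS2}. It is homogeneous for the Maslov grading. Over $\ff[\hbar]$ it is therefore Khovanov's map multiplied by a single power $\hbar^j$. At $\hbar=0$ its cone computes $\Hi$ of a diagram with one crossing, which represents an unlink of $\min(c_v,c_{v'})$ components. By the previous step and invariance, this group has dimension $2^{\min(c_v,c_{v'})}$. So the edge map is nonzero at $\hbar=0$, and $j=0$. This proves (i). Both $\delta$-gradings increase by one along every edge, so they agree up to an overall shift.
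\end{proof}

\subsection{Proof of Theorem~\ref{delta}}
Suppose that the Ozsv\'ath-Szab\'o spectral sequence of $\kappa$ is $\delta$-graded. The spectral sequence of $\kappa\amalg O$ consists of two shifted copies of it, so it is $\delta$-graded as well.

We claim that, for each $s\geq1$, the complex in Proposition~\ref{cube} is homotopy equivalent over $\ff[\hbar]$ to a graded complex $E_s\otimes\ff[\hbar]$ with two properties. Its differential raises $i$ by at least $s$, and at $\hbar=1$ it gives the same spectral sequence from the page $E_s$ on. For $s=1$ there is nothing to prove. Given the claim for $s$, the part of the differential which raises $i$ by exactly $s$ specializes to $d_s$ at $\hbar=1$. Since $d_s$ raises $\delta$ by one, this part contains no positive power of $\hbar$. Choose a bigraded contraction of $(E_s,d_s)$ onto its homology $E_{s+1}$, and extend it linearly over $\ff[\hbar]$. Homological perturbation then gives the claim for $s+1$.

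For $s$ large the differential is zero. The homology at $\hbar=0$ therefore has the same dimension as the homology at $\hbar=1$, that is,
$$\dim\Hi(\kappa)=2\dim\HF(\Sigma(\kappa)).$$
For $\kappa=T_{p,q}$ with $q$ large, this contradicts Theorem~\ref{growth}. The last statement of the theorem follows because the differential $d_s$ in \cite{Sz} has bidegree $(s,2s-2)$, and so raises $\delta$ by one. \qed

\subsection{Proof of Corollary~\ref{cover}}
Let $q$ be odd and prime to $p$. Then $\Sigma(T_{p,q})$ is the Brieskorn sphere $\Sigma(2,p,q)$. This is also the branched double cover of a Montesinos knot $\kappa_q$ \cite{Mo}. The knot $\kappa_q$ is built from rational tangles $1/2$, $b/p$, $b'/q$, with $0<b<p$ and $0<b'<q$, together with $e\leq2$ half-twists. The checkerboard graph of its standard diagram has
$$2pq\,\bigl(e+1/2+b/p+b'/q\bigr)\leq10pq$$
spanning trees. Khovanov homology is computed by a complex with two generators for each spanning tree \cite{CK}. By Proposition~\ref{cube},
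$$\dim\Hi(\kappa_q)\leq\dim Kh(\kappa_q)\leq20pq.$$
For $q$ large this is less than $\dim\Hi(T_{p,q})$. \qed

\section{Further questions}

This section contains only speculation.

\subsection{Smaller examples}
The size of $p$ was used only in Lemma~\ref{collapse}. A comparison with the stable Khovanov homology conjectured in \cite{GOR} suggests that Theorem~\ref{growth} already holds for $p=7$. It also suggests that the degree of growth tends to infinity with $p$. For the latter one would need a version of Lemma~\ref{indep} for more strands.

\subsection{The fixed locus theories}
Corollary~\ref{cover} shows that $\Hi$ depends on the covering involution of $\Sigma(\kappa)$, and not just on the manifold. It would be interesting to have a description of it in those terms. The same question arises for the invariants proposed in \cite[Section 10.2]{M2} for $n>2$.

\end{document}
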